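\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{fullpage}

\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OPT}{{\tt OPT}}
\newcommand{\Rev}{{\tt REV}}
\newcommand{\LP}{{\tt LP}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\vt}{\mathbf t}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Exactly Truthful Near-Optimal Auctions via Sparse Priors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a method for designing auctions that are exactly Bayesian Incentive Compatible (BIC), satisfy individual rationality and hard budgets ex-post, and raise a $1-\epsilon$ fraction of the optimal revenue. For multi-unit auctions with independent buyers, the running time is $\epsilon^{-2}$ times a polynomial in the input length and $\log(1/\epsilon)$. The algorithm of Bhalgat, Gollapudi and Munagala for this problem is pseudo-polynomial and only $\epsilon$-BIC, and later reductions still lose an additive term proportional to the largest value. Our method extends to an approximation-preserving reduction from revenue maximization to virtual welfare maximization over arbitrary outcome spaces, with exact BIC and no additive loss. We also show that the remaining $\epsilon$ is unavoidable. Running an exactly optimal multi-unit auction is $\#\mathrm P$-hard, even with two types per buyer and no budgets, and no black-box reduction improves the exponent in $\epsilon^{-2}$.
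\end{abstract}

\section{Introduction}
A seller faces $n$ buyers whose types are drawn independently from known finite distributions, and seeks the Bayesian Incentive Compatible (BIC) auction of largest expected revenue. Outside the single-parameter world of Myerson~\cite{Mye81}, the generic description of this auction is a linear program of size exponential in $n$. In special cases, such as a single item, Border's theorem compresses the program exactly~\cite{Bor91,AFHHM12,CDW12a}. Elsewhere, efficient algorithms rely on sampling, and the sampling error shows up in the incentives and in the revenue.

The main theorem of Bhalgat, Gollapudi and Munagala~\cite[Theorem~4.1]{BGM13} is of this kind. For multi-unit auctions with hard budgets, it gives an ex-post individually rational (IR), $\epsilon$-BIC mechanism with revenue $\OPT-\epsilon$. The time is polynomial in a number $L$ that bounds both the values and the inverse probabilities of the types. The reduction of Cai, Daskalakis and Weinberg~\cite{CDW12b,CDW13} makes the same two errors. Cai, Oikonomou, Velegkas and Zhao~\cite{COVZ21} asked whether these errors are inevitable, and removed the error in incentives for buyers without budgets, under ex-interim IR. Their revenue loss is still $\epsilon V$, where $V$ is the largest value. With rare types or tight budgets, $\OPT$ can be exponentially smaller than $V$. This leaves the question: {\em If incentives, rationality and budgets must all hold exactly, how close to the optimal revenue can a polynomial time auction come?}

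\paragraph{\bf Our Contributions}
We show that it can come within any factor $1-\epsilon$, in time polynomial in $1/\epsilon$ and the input length $\ell$, and that it cannot reach the optimum unless $\mathrm P^{\#\mathrm P}=\mathrm{BPP}$. For multi-unit auctions the guarantees compare as follows.

\begin{center}\small
\begin{tabular}{l|lllll}
 & incentives & IR & budgets & revenue & time\\ \hline
\cite{BGM13} & $\epsilon$-BIC & ex-post & yes & $\OPT-\epsilon$ & $\poly(\ell,L,1/\epsilon)$\\
\cite{CDW13,DDW15} & $\epsilon V$-BIC & ex-post & yes & $\OPT-\epsilon V$ & $\poly(\ell,1/\epsilon)$\\
\cite{COVZ21} & BIC & ex-interim & no & $\OPT-\epsilon V$ & $\poly(\ell,1/\epsilon)$\\
Theorem~\ref{thm:main} & BIC & ex-post & yes & $(1-\epsilon)\OPT$ & $\epsilon^{-2}\poly(\ell,\log\frac1\epsilon)$
\end{tabular}
\end{center}
Our guarantees have no failure probability, and the mechanism uses no Bernoulli factory.

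\paragraph{\bf Informal Problem Statements and Our Results}
\begin{itemize}
\item {\em Multi-unit auctions} (Section~\ref{sec:multi-unit}): The last row of the table holds for arbitrary valuations over $m$ identical items, with public or private budgets.
\item {\em General settings} (Section~\ref{sec:framework}): An $\alpha$-approximation algorithm for virtual welfare yields an exactly BIC mechanism with revenue $(\alpha-\epsilon)\OPT$. The feasible allocations need not be downward closed, and the buyers' utilities need not be linear. Appendix~\ref{sec:applications} applies this to multi-item and procurement auctions.
\item {\em Lower bounds} (Section~\ref{sec:lower}): Running an optimal multi-unit auction is $\#\mathrm P$-hard, and under the randomized Exponential Time Hypothesis some power of $1/\epsilon$ is necessary. A black-box reduction needs $\epsilon^{-2+o(1)}$ oracle calls.
\item {\em Boundaries of these results} (Appendices~\ref{sec:correlated} and~\ref{sec:constant}): For correlated buyers even a $0.95$-approximation is NP-hard, so independence cannot simply be dropped. For constant $m$ and public budgets, the exact optimum takes polynomial time.
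\end{itemize}
Two extensions studied in~\cite{BGM13}, envy-freeness and a seller with non-linear utility, lie outside our revenue guarantee.

\paragraph{\bf Overview of the Technique}
We write the prior as an average of random {\em sparse priors}. Each has polynomial support, and each gives every buyer exactly his true marginal distribution. On receiving the reports, the mechanism draws a sparse prior from its posterior given those reports. It then solves the linear program for that prior, without being told which profile is real, and executes the solution at the reported profile. Every incentive constraint of this mechanism is an average of constraints that the small programs enforce, so it holds exactly.

It remains to show that the small programs have nearly the full value. The optimal mechanism violates their constraints slightly, and we repair it so that its ex-interim quantities become exact multiples of the original ones, up to terms that do not depend on the report. The cost of the repair depends on the sampling error over halfspaces, which is insensitive to the scale of the values. The repair occurs only in the analysis.

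\paragraph{\bf Related Work}
Hiding the real input in a sample and solving the sampled program is an idea of Dughmi and Xu~\cite{DX16}. They use independent samples and obtain approximate incentive compatibility in Bayesian persuasion; see~\cite{LRSYZ25} for a use in selling data. Replica-surrogate matching~\cite{HKM11} hides a single buyer's report in a similar way. It was made exactly truthful in polynomial time by Bernoulli factories~\cite{DHKN17,COVZ21}, which also appear in the constant-factor mechanisms of~\cite{BMMP24}. Sampling with prescribed marginals and random shifts comes from numerical integration~\cite{MBC79,CP76}. Lemma~\ref{lem:means} is a relative of the mean-cross lemma of robust statistics~\cite{ZJS22}, and Lemma~\ref{lem:solve} is the standard use of an approximate dual oracle~\cite{CV02,CDW13}.

Gopalan, Nisan and Roughgarden~\cite{GNR15} show that the optimal {\em revenue} is $\#\mathrm P$-hard to compute for public projects, although the optimal mechanism there is easy to run. Hardness of the mechanism itself is known for exponentially large type spaces~\cite{DDT14} and for dominant strategies~\cite{LLW26}. Our reduction borrows the threshold structure of~\cite{GNR15} and, like~\cite{DDT14}, reads the answer from the allocation at one profile.

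\section{Preliminaries}\label{sec:prelim}
Buyer $i\in[n]$ has a finite type space $T_i$, and has type $s\in T_i$ with rational probability $f_i(s)>0$. These numbers are part of the input. We write $N=\sum_i|T_i|$. A profile $\vt=(t_1,\ldots,t_n)$ has probability $\mu(\vt)=\prod_if_i(t_i)$. An {\em action} specifies allocations and payments, and a {\em rule} $x$ maps profiles to lotteries over actions. For a distribution $\nu$ over profiles, $\E_{\nu,x}$ is the expectation over $\vt\sim\nu$ and $a\sim x(\vt)$. We write $y^+=\max\{y,0\}$ and take $\epsilon\in(0,1/2)$.

\subsection{Bayesian Incentive Compatibility}
Let $u_i(s;a)$ be the utility of action $a$ to buyer $i$ of type $s$, and put
\[
U_i^{\nu,x}(s',s)=\E_{\nu,x}\left[u_i(s;a)\mid t_i=s'\right].
\]
By independence, $U_i^{\mu,x}(s',s)$ is the expected utility of reporting $s'$ when the true type is $s$. The rule is {\em BIC} if $U_i^{\mu,x}(s,s)\ge U_i^{\mu,x}(s',s)$ for all $i,s,s'$. It is {\em ex-post IR} if a truthful buyer has non-negative utility in every realization, and {\em ex-interim IR} if $U_i^{\mu,x}(s,s)\ge0$ for all $i,s$.

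\subsection{Problem Statement}
In a {\em multi-unit auction} there are $m$ identical items. The input lists the value $v_i(q,s)\ge0$ of type $s$ for each quantity $q\in\{0,\ldots,m\}$, with $v_i(0,s)=0$, and a budget $B_i(s)\ge0$. After scaling, these are integers. Budgets are {\em public} if $B_i(s)$ does not depend on $s$. Payments are non-negative. Receiving $q$ items for a payment $p$ has utility $v_i(q,s)-p$ if $p\le B_i(s)$, and $-\infty$ otherwise. We let $\OPT$ be the supremum of the expected revenue over all BIC, ex-post IR rules. Such rules respect budgets ex-post.

\paragraph{\bf Running Times}
A {\em mechanism} is a randomized algorithm that reads the instance, $\epsilon$ and the reports, and outputs an action. Its running time includes all preprocessing, and $\ell$ is the binary length of the instance. Our upper bounds hold in the worst case, provided the algorithm may draw a uniform integer from a given range. With fair coins only, rejection sampling gives the same bounds in expectation.

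\section{Sparse Priors with Exact Marginals}\label{sec:sparse}
In this section we construct the sparse priors and prove the facts about them that the later sections use.

Let $D$ be the least common denominator of the $f_i(s)$. For each $i$, cut the cycle $\Z_D$ into intervals $I_i(s)$ of length $Df_i(s)$, and let $\tau_i:\Z_D\to T_i$ equal $s$ on $I_i(s)$. Fix an integer $K$. For a matrix of shifts $\theta\in\Z_D^{K\times n}$, a row $k\in[K]$ and a point $\omega\in\Z_D$, define the profile
\[
\vt^\theta(k,\omega)=\big(\tau_1(\theta_{k1}+\omega),\ldots,\tau_n(\theta_{kn}+\omega)\big).
\]
The {\em sparse prior} $\nu_\theta$ is the distribution of this profile for uniform $(k,\omega)$. The symbol $\E_\theta$ always refers to uniform $\theta$.

\begin{algorithm}[ht]
\caption{{\sc Plant}$(\vt)$}
\begin{algorithmic}
\STATE Draw $k\in[K]$ and $\omega\in\Z_D$ uniformly.
\STATE For each $i$, draw $y_i\in I_i(t_i)$ uniformly and set $\theta_{ki}\leftarrow y_i-\omega$.
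\STATE Draw all other entries of $\theta$ uniformly, and {\bf return} $\theta$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:plant}
(a) For every $\theta$, the marginals of $\nu_\theta$ are $f_1,\ldots,f_n$. Its support has at most $KN$ profiles, which can be listed with their probabilities in time $K\poly(\ell,\log K)$. (b) {\sc Plant}$(\vt)$ returns $\theta$ with probability $D^{-Kn}\nu_\theta(\vt)/\mu(\vt)$.
\end{lemma}
\begin{proof}
(a) Fix a row $k$. The point $\theta_{ki}+\omega$ is uniform, so the row alone has the right marginals. As $\omega$ goes around the cycle, coordinate $i$ changes at no more than $|T_i|$ known positions. Sorting these positions cuts the cycle into at most $N$ arcs on which the profile is constant.

(b) Given $(k,\omega)$, the output is uniform among the $D^{Kn}\mu(\vt)$ matrices with $\vt^\theta(k,\omega)=\vt$. Now average over $(k,\omega)$.
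\end{proof}

\begin{definition}\label{def:planted}
Suppose that for each $\theta$ we have a rule $x^\theta$ on $\supp\nu_\theta$. On reports $\vt$, the {\em planted mechanism} draws $\theta$ from {\sc Plant}$(\vt)$ and then draws an action from $x^\theta(\vt)$.
\end{definition}

\begin{lemma}\label{lem:transfer}
The planted mechanism $x$ satisfies $\E_{\mu,x}[g]=\E_\theta\,\E_{\nu_\theta,x^\theta}[g]$ for every function $g(\vt,a)$. In particular,
\[
U_i^{\mu,x}(s',s)=\E_\theta\,U_i^{\nu_\theta,x^\theta}(s',s)\qquad\forall i,\ s,s'\in T_i.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:plant}(b), the pair $(\vt,\theta)$ has probability $D^{-Kn}\nu_\theta(\vt)$. This shows that $\vt\in\supp\nu_\theta$ always, and proves the first claim. For the second, take $g=\one[t_i=s']\,u_i(s;a)/f_i(s')$ and use Lemma~\ref{lem:plant}(a).
\end{proof}

We next measure how well $\nu_\theta$ imitates $\mu$. For finitely supported distributions $P,Q$ on $\R^d$, let $\disc(P,Q)$ be the maximum of $|P(H)-Q(H)|$ over closed halfspaces $H$. Fix a rule $x$ that is defined on all profiles and uses finitely many actions. A {\em test} is a triple $(i,s,g)$, where $s\in T_i$ and $g(\vt,a)$ is a vector-valued function. Its {\em error} is $\disc(P,Q_\theta)$, where $P$ and $Q_\theta$ are the distributions of $g(\vt,a)$ given $t_i=s$ under $(\mu,x)$ and $(\nu_\theta,x)$ respectively.

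\begin{lemma}\label{lem:vc}
Let $\delta(\theta)$ be the largest error among $J$ fixed tests of dimension at most $d$. Then $\E_\theta\,\delta(\theta)=O\big(\sqrt{(d+\log J)/K}\big)$, with an absolute constant.
\end{lemma}
\begin{proof}
Fix a test, and let $\nu_k$ be the distribution of $\vt^\theta(k,\omega)$ for uniform $\omega$. The $\nu_k$ are independent and have mean $\mu$. Each gives the event $t_i=s$ probability exactly $f_i(s)$. Hence $\nu_\theta(\cdot\mid t_i=s)$ is the unweighted average of the $\nu_k(\cdot\mid t_i=s)$, and each of these has mean $\mu(\cdot\mid t_i=s)$.

Given $\theta$, draw independently for each $k$ a profile from $\nu_k(\cdot\mid t_i=s)$ and an action from $x$, and let $Z_k$ be the value of $g$. Unconditionally, the $Z_k$ are independent samples from $P$. Their empirical distribution $\widehat P$ satisfies $\E[\widehat P\mid\theta]=Q_\theta$. For a set family of VC dimension $h$, the expected largest deviation of an empirical distribution on $K$ samples is $O(\sqrt{h/K})$~\cite[Theorem~8.3.23]{Ver18}. Halfspaces have $h\le d+1$, so Jensen's inequality gives
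\[
\E_\theta\disc(P,Q_\theta)\le\E\disc(P,\widehat P)=O\big(\sqrt{d/K}\big).
\]
Changing one row of $\theta$ changes the error by at most $1/K$. By McDiarmid's inequality~\cite{McD89}, the error exceeds its mean by $y$ with probability at most $e^{-2Ky^2}$. A union bound over the tests and integration over $y$ finish the proof.
\end{proof}

The bound involves neither the values nor the probabilities $f_i(s)$. The last lemma of this section turns it into exact identities between means.

\begin{lemma}\label{lem:means}
Let $\disc(P,Q)\le\delta$.
\begin{itemize}
\item[(a)] There are a function $\kappa:\R^d\to[0,1]$ and a point $c\in\conv(\supp P\cup\{0\})$ such that
\[ \E_P[z]=\E_Q[\kappa(z)z]+\delta c.\]
\item[(b)] If a polytope $C$ contains both supports, then $\E_P[z]-\E_Q[z]\in\delta(C-C)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The possible right-hand sides form a compact convex set. The maximum of a linear functional $w$ over this set is $\E_Q[(w\cdot z)^+]+\delta M$, where $M=\max_{z\in\supp P}(w\cdot z)^+$. On the other hand,
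\[
w\cdot\E_P[z]\le\int_0^MP(w\cdot z\ge y)\,dy\le\int_0^M\big(Q(w\cdot z\ge y)+\delta\big)\,dy\le\E_Q[(w\cdot z)^+]+\delta M.
\]
So no hyperplane separates $\E_P[z]$ from the set.

(b) The number $w\cdot(\E_P[z]-\E_Q[z])$ is the integral of $P(w\cdot z\ge y)-Q(w\cdot z\ge y)$ over $y$ from $\min_Cw\cdot z$ to $\max_Cw\cdot z$. It is therefore at most $\delta\max_{z\in C-C}w\cdot z$, and we conclude in the same way.
\end{proof}

\section{Multi-unit Auctions}\label{sec:multi-unit}
This section proves the main theorem. We treat public budgets first and private budgets in Section~\ref{sec:private}.

\begin{theorem}\label{thm:main}
For multi-unit auctions with public or private budgets, there is a mechanism that is exactly BIC, is ex-post IR, respects budgets ex-post, and has expected revenue at least $(1-\epsilon)\OPT$. It runs in time $\epsilon^{-2}\poly(\ell,\log(1/\epsilon))$.
\end{theorem}

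A buyer who reports $s$ and receives $q$ items can be charged at most $c_i(q,s)=\min\{B_i(s),v_i(q,s)\}$. Any smaller payment can be replaced by a lottery over $0$ and $c_i(q,s)$ with the same mean. So at profile $\vt$ it suffices to use the finite set $\F(\vt)$ of actions $a=(a_1,\ldots,a_n)$ with
\[
a_i=(q_i,p_i),\qquad \sum_iq_i\le m,\qquad p_i\in\{0,c_i(q_i,t_i)\}.
\]
Write $\bot=(0,0)$. From now on $u_i(s;a)=v_i(q_i,s)-p_i$, and $r_i(s;a)=p_i$ is the seller's payoff from buyer $i$. Let $E_i=T_i\times T_i$; this set will shrink for private budgets. For any distribution $\nu$ with marginals $f_i$, consider the following program $\LP(\nu)$ over rules $x$ that assign to each $\vt\in\supp\nu$ a lottery over $\F(\vt)$:
\begin{align}
\mbox{Maximize}\quad&\E_{\nu,x}\Big[\sum_ir_i(t_i;a)\Big]=\sum_i\sum_{s\in T_i}f_i(s)\,\E_{\nu,x}[r_i(s;a)\mid t_i=s]\label{eq:obj}\\
\mbox{subject to}\quad&U_i^{\nu,x}(s,s)\ge U_i^{\nu,x}(s',s)\qquad\forall i,\ (s',s)\in E_i.\label{eq:ic}
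\end{align}
Let $\val(\nu)$ be its value. The constant action $(\bot,\ldots,\bot)$ is feasible, so $\val(\nu)\ge0$. With public budgets, $\val(\mu)=\OPT$. For a correlated $\nu$, the constraints~(\ref{eq:ic}) are not the incentive constraints of buyers who believe in $\nu$. They are chosen because their average over $\theta$ is the BIC constraint under $\mu$.

\subsection{The Value of the Sparse Program}
Fix an optimal solution $x^*$ of $\LP(\mu)$. Let $\psi_i(a_i)=\big(u_i(s;a),r_i(s;a)\big)_{s\in T_i}\in\R^{2|T_i|}$, and note that $\psi_i(\bot)=0$. Let $\delta=\delta(\theta)$ be the largest error of the $N$ tests $(i,s,\psi_i)$ under $x^*$.

\begin{lemma}\label{lem:repair}
For every $\theta$, $\val(\nu_\theta)\ge\val(\mu)/(1+n\delta)$.
\end{lemma}
\begin{proof}
Write $\nu=\nu_\theta$, and apply Lemma~\ref{lem:means}(a) to each test. We get a function $\kappa_{is}$ with values in $[0,1]$ and a lottery $R_{is}$ such that
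\begin{equation}\label{eq:repair}
\E_{\mu,x^*}[\psi_i\mid t_i=s]=\E_{\nu,x^*}[\kappa_{is}(\psi_i)\,\psi_i\mid t_i=s]+\delta\,\E_{R_{is}}[\psi_i].
\end{equation}
The lottery $R_{is}$ ranges over $\bot$ and the outcomes that $x^*$ can give to buyer $i$ when he reports $s$. Define a rule $x$ at profile $\vt$ as follows.
\begin{itemize}
\item With probability $1/(1+n\delta)$, draw $a\sim x^*(\vt)$. Keep each $a_i$ with probability $\kappa_{it_i}(\psi_i(a_i))$, and otherwise replace it by $\bot$.
\item For each $i$, with probability $\delta/(1+n\delta)$, give buyer $i$ an outcome drawn from $R_{it_i}$ and give all others $\bot$.
\end{itemize}
All these actions lie in $\F(\vt)$. Since $\psi_i(\bot)=0$, identity~(\ref{eq:repair}) says that
\[
\E_{\nu,x}[\psi_i\mid t_i=s]=\frac{\E_{\mu,x^*}[\psi_i\mid t_i=s]}{1+n\delta}\qquad\forall i,\ s\in T_i.
\]
Every conditional expectation in~(\ref{eq:obj}) and~(\ref{eq:ic}) is a coordinate of one of these vectors. Hence $x$ is feasible and has the stated value.
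\end{proof}

\subsection{Efficient Computation}
To solve $\LP(\nu_\theta)$ we use the following problem, in which the rational weights $w_{is}$ may have either sign.

\begin{center}
\fbox{\begin{minipage}{5.4in}
{\sc Oracle}$(\vt,w)$: Maximize $\sum_i\big(r_i(t_i;a)+\sum_{s\in T_i}w_{is}\,u_i(s;a)\big)$ over $a\in\F(\vt)$.
\end{minipage}}
\end{center}

An oracle is {\em $\alpha$-approximate}, for $0<\alpha\le1$, if it returns an action whose objective is at least $\alpha$ times the maximum. Multi-unit auctions have an exact oracle, as observed in~\cite{BGM13}. Let $\gamma_i(q,t_i)$ be the contribution of buyer $i$ when he gets $q$ items at the better of his two payments. Then the maximum is $W[n,m]$, where $W[0,\cdot]=0$ and
\[
W[i,j]=\max_{0\le q\le j}\big(W[i-1,j-q]+\gamma_i(q,t_i)\big).
\]
We state the next lemma for general $\alpha$, since Section~\ref{sec:framework} will need it. Its proof uses only that the $u_i$ and $r_i$ are integers of $\poly(\ell)$ bits, and that we know an action with non-negative payoff that lies in every $\F(\vt)$.

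\begin{lemma}\label{lem:solve}
Given $\theta$, $\eta\in(0,1)$ and an $\alpha$-approximate oracle, we can compute a feasible solution of $\LP(\nu_\theta)$ with value at least $(\alpha-\eta)^+\val(\nu_\theta)$. This takes $K\poly(\ell,\log K,\log(1/\eta))$ steps and oracle calls.
\end{lemma}
\begin{proof}
Write $\nu=\nu_\theta$. For a deterministic rule $\xi$ on $\supp\nu$, let $R(\xi)$ be its objective, and let $G(\xi)$ be the vector of its at most $N^2$ slacks in~(\ref{eq:ic}). The program asks for a distribution over such rules that maximizes $\E R$ subject to $\E G\ge0$. The constant action gives a rule $\xi_0$ with $G(\xi_0)=0$ and $R(\xi_0)\ge0$.

The probabilities $\nu(\vt)$ are multiples of $1/(KD)$, so $R(\xi)$ and $G(\xi)$ have $\poly(\ell,\log K)$ bits. A basic solution uses at most $N^2+1$ rules. Hence the numerator and denominator of $\val(\nu)$ are at most $2^\Lambda$, for a computable $\Lambda=\poly(\ell,\log K)$. The same holds when the program is restricted to any set of rules containing $\xi_0$.

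For multipliers $\lambda\ge0$, the quantity $R(\xi)+\lambda\cdot G(\xi)$ is the average over $\vt\sim\nu$ of the objective of {\sc Oracle}$(\vt,w)$ at $\xi(\vt)$, where
\[
w_{is}=\frac1{f_i(t_i)}\sum_{s':(s',s)\in E_i}\lambda_{is's}\big(\one[t_i=s]-\one[t_i=s']\big).
\]
So at most $KN$ oracle calls produce a rule $\xi_\lambda$ with
\begin{equation}\label{eq:lagrange}
R(\xi_\lambda)+\lambda\cdot G(\xi_\lambda)\ge\alpha\max_\xi\big(R(\xi)+\lambda\cdot G(\xi)\big)\ge\alpha\val(\nu).
\end{equation}

Given a target $z$, run the ellipsoid method on the system
\[
\lambda\ge0,\qquad R(\xi)+\lambda\cdot G(\xi)\le z\quad\forall\xi.
\]
Answer a query $\lambda$ with a violated sign constraint if there is one, and otherwise with the constraint of $\xi_\lambda$. If that constraint is not violated, stop; then $z\ge\alpha\val(\nu)$ by~(\ref{eq:lagrange}). The method takes time polynomial in the dimension and the length of one inequality, and if every query is answered by a violated inequality, then the returned inequalities have no common solution~\cite[Chapter~6]{GLS88}. In that case we solve the program restricted to the returned rules and $\xi_0$. It is feasible, and by duality its value exceeds $z$.

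Now bisect on $z$, starting from $[0,2^\Lambda]$ and the solution $\xi_0$. The upper end always remains at least $\alpha\val(\nu)$, and we always hold a feasible solution with value at least the lower end. Stop when the gap is at most $\eta2^{-\Lambda}$. Since $\val(\nu)$ is either $0$ or at least $2^{-\Lambda}$, the solution we hold is good enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for public budgets]
By Lemma~\ref{lem:vc}, some $K=O(n^2N/\epsilon^2)$ gives $n\,\E_\theta\delta\le\epsilon/2$. Let $x^\theta$ be the output of Lemma~\ref{lem:solve} with $\alpha=1$ and $\eta=\epsilon/2$. This computation reads $\theta$ but not the reports. Run the planted mechanism, which needs $x^\theta$ only for the one $\theta$ that it draws.

The action always lies in $\F(\vt)$, so supply, IR and budgets hold ex-post. Every $x^\theta$ satisfies~(\ref{eq:ic}), so the mechanism is BIC by Lemma~\ref{lem:transfer}. By the same lemma and Lemma~\ref{lem:repair}, its revenue is at least
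\[
(1-\epsilon/2)\,\E_\theta\val(\nu_\theta)\ge(1-\epsilon/2)(1-n\,\E_\theta\delta)\val(\mu)\ge(1-\epsilon)\val(\mu).\qedhere
\]
\end{proof}

\subsection{Handling Private Budgets}\label{sec:private}
As in~\cite{BGM13}, we deter overstated budgets by a rare threat. Here the threat must itself be BIC and ex-post IR. Let $b_i(s)=\max_qc_i(q,s)$ be the most that a report $s$ can ever be charged, and redefine
\[
E_i=\{(s',s):b_i(s')\le B_i(s)\}.
\]
For these pairs, the misreport never leads to a payment above the true budget, so the true utility is $u_i$. Thus every BIC, ex-post IR rule satisfies~(\ref{eq:ic}), and $\val(\mu)\ge\OPT$. The proof above, run with $\epsilon/2$, gives a mechanism that satisfies~(\ref{eq:ic}) under $\mu$ and has revenue at least $(1-\epsilon/2)\OPT$.

With probability $\epsilon/2$ we run the following threat instead. Pick a buyer $i$ and a type $\hat s\in T_i$ uniformly, and let $\hat q$ maximize $c_i(\cdot,\hat s)$. All other buyers get $\bot$, and so does $i$ if $b_i(t_i)=0$. Otherwise $i$ gets $\hat q$ items. They are free unless $t_i=\hat s$, in which case he pays $b_i(\hat s)$ with probability $1/b_i(\hat s)$. These actions lie in $\F(\vt)$.

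In the threat, all reports with $b_i>0$ get the same lottery over quantities and the same expected payment. We check~(\ref{eq:ic}) for a pair $(s',s)\in E_i$.
\begin{itemize}
\item If $b_i(s')=0$, lying yields $0$, and the truth yields at least $0$.
\item If $b_i(s')>0$ and $b_i(s)>0$, the two reports yield the same utility.
\item If $b_i(s')>0=b_i(s)$, then $B_i(s)>0$. So type $s$ values every quantity at $0$, and lying yields negative utility.
\end{itemize}
For $(s',s)\notin E_i$, the report $s'$ is charged $b_i(s')>B_i(s)$ with positive probability, which has utility $-\infty$. The combined mechanism is therefore BIC, and its revenue is at least $(1-\epsilon)\OPT$. This completes the proof of Theorem~\ref{thm:main}.

\section{Overall Framework for Optimal Auction Design}\label{sec:framework}
We now allow arbitrary outcome spaces, including those where one buyer's allocation cannot be changed without affecting the others. A {\em setting} has the following ingredients.
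\begin{itemize}
\item {\em Actions:} a finite set $\F$ of tuples $a=(o;a_1,\ldots,a_n)$, with a public part $o$ and private parts $a_i$. Let $\mathcal O$ be the set of public parts that occur.
\item {\em Ex-post constraints:} for each $s\in T_i$, a set $A_i(s)$ of admissible pairs $(o,a_i)$. These encode IR and budgets. We put $\F(\vt)=\{a\in\F:(o,a_i)\in A_i(t_i)\ \forall i\}$.
\item {\em Payoffs:} integer utilities $u_i(s;a)$ and seller's payoffs $r_i(s;a)$, which depend on $a$ only through $(o,a_i)$ and are otherwise arbitrary.
\item {\em Incentive constraints:} sets $E_i\subseteq T_i\times T_i$. Taking all pairs gives BIC.
\end{itemize}

\begin{definition}
A setting is {\em cancellable} if there is a symbol $\bot$ such that (a) $\F$ is closed under replacing any private part by $\bot$, and (b) $(o,\bot)\in A_i(s)$ and $r_i(s;o,\bot)\ge0$ for all $i$, $s\in T_i$ and $o\in\mathcal O$.
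\end{definition}

For buyers with non-negative values, this places no restriction on the feasible allocations: let $o$ be the whole allocation, let $a_i$ be the payment, and let $\bot$ be the zero payment.

The program $\LP(\nu)$ and the oracle are defined as before, and $\OPT=\val(\mu)$. The set $\F$ is accessed only through the oracle. Here $\ell$ bounds the lengths of the prior, of an action and of a payoff, and payoffs can be evaluated in polynomial time.

\begin{theorem}\label{thm:framework}
In a cancellable setting with an $\alpha$-approximate oracle, there is a mechanism that always acts in $\F(\vt)$, satisfies all incentive constraints exactly, and has expected payoff at least $(\alpha-\epsilon)\OPT$. It uses $\epsilon^{-2}\poly(\ell,\log(1/\epsilon))$ steps and oracle calls.
\end{theorem}

The mechanism is unchanged, and only Lemma~\ref{lem:repair} needs a replacement. Let $x^*$ be optimal for $\LP(\mu)$. Split the payoff vector $g_i(o,a_i)=\big(u_i(s;a),r_i(s;a)\big)_{s\in T_i}$ into
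\[
\phi_i(o)=g_i(o,\bot)\qquad\mbox{and}\qquad\psi_i(o,a_i)=g_i(o,a_i)-\phi_i(o).
\]
Let $\phi=(\phi_1,\ldots,\phi_n)$ and $C=\conv\phi(\mathcal O)\subseteq\R^{2N}$. For each $(i,s)$ we test $\psi_i$, $\phi$, and, for each $j\ne i$, the unit vector of $\R^{T_j}$ indexed by $t_j$. Let $\delta=\delta(\theta)$ be the largest error under $x^*$. Halfspaces cut out every set of unit vectors, so
\begin{equation}\label{eq:pairwise}
\sum_{s'\in T_j}\big|\nu_\theta(t_j=s'\mid t_i=s)-f_j(s')\big|\le2\delta\qquad\forall j\ne i,\ s\in T_i.
\end{equation}

\begin{lemma}\label{lem:general}
For every $\theta$, $\val(\nu_\theta)\ge(1-13nN\delta)\val(\mu)$.
\end{lemma}
\begin{proof}
Write $\nu=\nu_\theta$. Both values are non-negative, so we may assume $\delta\le1/(4n)$.

\smallskip\noindent{\em Private parts.} Choose $\kappa_{is}$ and $R_{is}$ satisfying~(\ref{eq:repair}). Now $R_{is}$ is a lottery over pairs $(o,a_i)$ that either have $a_i=\bot$ or occur under $x^*$ when $t_i=s$. Let $x^0$ be the rule that draws $a\sim x^*(\vt)$, keeps $o$, and keeps each $a_i$ with probability $\kappa_{it_i}(\psi_i)$, cancelling it otherwise. Let $x^{is}$ be the rule that draws $(o,a_i)\sim R_{is}$, implements $o$ whatever the reports are, and gives $a_i$ to buyer $i$ if $t_i=s$. All its other private parts are $\bot$. These rules act in $\F(\vt)$. Under $x^{is}$, the mean of $\phi$ is the same point $c_{is}\in C$ at every profile.

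\smallskip\noindent{\em Public part.} We must still correct the errors
\[
e_{is}=\E_{\mu,x^*}[\phi\mid t_i=s]-\E_{\nu,x^*}[\phi\mid t_i=s].
\]
If they all vanish, skip this step and take $\beta=0$ below. Otherwise give the linear span of $C-C$ the norm whose unit ball is $C-C$. By Lemma~\ref{lem:means}(b), $\|e_{is}\|\le\delta$.

Let $\mathcal V$ be the space of families $y=(y_{is})$ of vectors in this span for which $\bar y=\sum_sf_i(s)y_{is}$ does not depend on $i$, with norm $\max_{i,s}\|y_{is}\|$. Since $\mu$ and $\nu$ have the same marginals, $\sum_sf_i(s)e_{is}=\E_{\mu,x^*}[\phi]-\E_{\nu,x^*}[\phi]$, and so $e\in\mathcal V$. For $y\in\mathcal V$ define
\[
\Delta_y(\vt)=\sum_jy_{jt_j}-(n-1)\bar y,\qquad(\Gamma y)_{is}=\E_\nu[\Delta_y(\vt)\mid t_i=s].
\]
The linear map $\Gamma$ sends $\mathcal V$ to itself, because $\sum_sf_i(s)(\Gamma y)_{is}=\E_\nu[\Delta_y]$. Moreover,
\[
(\Gamma y)_{is}-y_{is}=\sum_{j\ne i}\sum_{s'\in T_j}\big(\nu(t_j=s'\mid t_i=s)-f_j(s')\big)\,y_{js'},
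\]
so~(\ref{eq:pairwise}) gives $\|\Gamma y-y\|\le2n\delta\|y\|\le\|y\|/2$. Hence $\Gamma y=e$ has a solution with $\|y\|\le2\delta$. For this $y$ we have $\|\Delta_y(\vt)\|\le4n\delta$ at every profile.

Next we use the classical fact that some $c\in C$ satisfies $c-C\subseteq d(C-c)$, where $d=\dim C\le2N$. To see it, let $c$ be the centroid of a largest $d$-simplex in $C$. Any $z\in C$ has barycentric coordinates $z_j\le1$, so $c+(c-z)/d$ has coordinates $(1-z_j)/d\ge0$ and lies in $C$.

It follows that $C-C\subseteq(2N+1)(C-c)$. With $\beta=4n(2N+1)\delta$, we get $c+\Delta_y(\vt)/\beta\in C$ for every $\vt$. Let $x^{\rm pub}$ be a rule that cancels all private parts and draws $o$ so that $\phi(o)$ has this mean. Then
\[
\beta\,\E_{\nu,x^{\rm pub}}[\phi\mid t_i=s]=\beta c+e_{is}.
\]

\smallskip\noindent{\em The mixture.} Let $W=1+N\delta+\beta\le1+13nN\delta$. Let $x$ mix $x^0$, each $x^{is}$, and $x^{\rm pub}$ with probabilities $1/W$, $\delta/W$ and $\beta/W$. Adding the contributions to $\psi_i$ and to $\phi_i$ gives
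\[
W\cdot\E_{\nu,x}[g_i\mid t_i=s]=\E_{\mu,x^*}[g_i\mid t_i=s]+h_i,
\]
where $h_i$ is the $i$th block of $h=\delta\sum_{j,s'}c_{js'}+\beta c$. The vector $h_i$ does not depend on the report $s$, so it cancels in~(\ref{eq:ic}). It is a non-negative combination of vectors $g_i(o,\bot)$, so it contributes non-negatively to~(\ref{eq:obj}). Thus $x$ is feasible and has value at least $\val(\mu)/W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:framework}]
There are $N(n+1)$ tests, each of dimension at most $2N$. By Lemma~\ref{lem:vc}, some $K=O(n^2N^3/\epsilon^2)$ gives $13nN\,\E_\theta\delta\le\epsilon/2$. Cancelling the private parts of any oracle answer gives the constant action required by Lemma~\ref{lem:solve}. Apply that lemma with $\eta=\epsilon/2$ and run the planted mechanism. By Lemmas~\ref{lem:transfer} and~\ref{lem:general}, it satisfies~(\ref{eq:ic}) under $\mu$, and its payoff is at least $(\alpha-\epsilon/2)^+(1-\epsilon/2)\OPT\ge(\alpha-\epsilon)\OPT$.
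\end{proof}

\section{Lower Bounds}\label{sec:lower}
One would like to set $\epsilon=0$ in Theorem~\ref{thm:main}, or at least to pay only $\poly(\log(1/\epsilon))$. In this section we rule out both under standard assumptions, and then show that the exponent $2$ in Theorem~\ref{thm:framework} is optimal.

Both proofs use a buyer $0$, without a budget, whose revenue has a kink at a prescribed probability $\rho\in[0,1]$. He may receive nothing, a {\em small} service or a {\em full} service. He has two equally likely types. Type $\mathsf L$ values the two services at $2\rho M$ and $(1+2\rho)M$, and type $\mathsf H$ values them at $0$ and $3M$. Let $X_{\mathsf L},X_{\mathsf H}$ be his ex-interim probabilities of full service, and $P_{\mathsf L},P_{\mathsf H}$ his ex-interim payments.

\begin{lemma}\label{lem:kink}
Every BIC, ex-interim IR rule satisfies
\[
P_{\mathsf L}+P_{\mathsf H}\le3(1+\rho)M-M|X_{\mathsf L}-\rho|-3M(1-X_{\mathsf H}).
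\]
Conversely, suppose $X_{\mathsf H}=1$, $X_{\mathsf L}=\rho$, type $\mathsf L$ otherwise gets the small service, and buyer $0$ always pays his reported value. Then truth-telling is optimal for him, and $P_{\mathsf L}+P_{\mathsf H}=3(1+\rho)M$.
\end{lemma}
\begin{proof}
IR for $\mathsf L$ gives $P_{\mathsf L}\le2\rho M+MX_{\mathsf L}$. IR and BIC for $\mathsf H$ give $P_{\mathsf H}\le3MX_{\mathsf H}+\min\{0,P_{\mathsf L}-3MX_{\mathsf L}\}$. Hence
\[
P_{\mathsf L}+P_{\mathsf H}\le3MX_{\mathsf H}+M\min\{2\rho+X_{\mathsf L},\,4\rho-X_{\mathsf L}\},
\]
which is the stated bound. In the converse, $P_{\mathsf L}=3\rho M$ and $P_{\mathsf H}=3M$. The truth yields utility $0$, while lying yields $0$ for $\mathsf H$ and $(2\rho-2)M\le0$ for $\mathsf L$.
\end{proof}

\subsection{Exactly Optimal Auctions}
The randomized Exponential Time Hypothesis says that, for some $c_0>0$, 3-SAT on $k$ variables has no bounded-error algorithm with time $O(2^{c_0k})$.

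\begin{theorem}\label{thm:hard}
Consider multi-unit auctions with monotone valuations, two equally likely types per buyer and no budgets, under either ex-post or ex-interim IR.
\begin{itemize}
\item[(a)] If a BIC, IR mechanism with revenue at least $(1-\epsilon)\OPT$ runs in expected time $\poly(\ell,\log(1/\epsilon))$ on every profile, then $\mathrm P^{\#\mathrm P}=\mathrm{BPP}$. In particular, this follows if an optimal mechanism runs in expected polynomial time.
\item[(b)] Under the randomized Exponential Time Hypothesis, there is a constant $c>0$ such that no such mechanism runs in time $\epsilon^{-c}\poly(\ell)$.
\end{itemize}
\end{theorem}
\begin{proof}
We reduce from the $\#\mathrm P$-hard problem of counting knapsack solutions. Given positive integers $b_1,\ldots,b_k$, we must count the sets $S\subseteq[k-1]$ with $\sum_{j\in S}b_j\le b_k$. Put $w_j=2^kb_j+2^{j-1}$, and let $Y(z)=\sum_jw_jz_j$ for $z\in\{0,1\}^k$. The values $Y(z)$ are distinct. The vectors with $Y(z)<w_k$ are exactly the solutions, so it suffices to find the rank of $z^*=(0,\ldots,0,1)$ in the order given by $Y$. By binary search, it suffices to decide for a given $j\in[2^k]$ whether $z^*$ lies in the set $G$ of the $j$ smallest vectors.

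Let $\rho=j/2^k$, $A=\sum_iw_i$ and $M=2^k(A+1)$. There are $m=k+1$ items. For buyer $0$, the full service is all $m$ items, and any smaller positive quantity is the small service. Buyer $i\in[k]$ has a uniform type $z_i\in\{0,1\}$ and values any positive quantity at $w_iz_i$.

Consider the rule that gives full service if $t_0=\mathsf H$ or $z\in G$. Otherwise it gives one item to buyer $0$ and one to each buyer with $z_i=1$. Everyone pays his reported value. This rule is ex-post IR. It is BIC by Lemma~\ref{lem:kink}, since no buyer $i\ge1$ can obtain positive utility. Therefore
\[
2\,\OPT\ge3(1+\rho)M+\E[Y(1-\one_G)].
\]
Now take any BIC, IR rule, with revenue $\Rev$. Let $\sigma(z)$ be its probability of full service at the profile $(\mathsf L,z)$, so that $X_{\mathsf L}=\E\sigma$. In expectation, buyers $1,\ldots,k$ pay at most the value they receive. Thus
\[
2\,\Rev\le P_{\mathsf L}+P_{\mathsf H}+\E[Y(1-\sigma)]+A(1-X_{\mathsf H}).
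\]
Let $y=\max_{z\in G}Y(z)+\frac12\le M$. Then $(Y-y)(\sigma-\one_G)\ge\frac12|\sigma-\one_G|$ at every $z$. By Lemma~\ref{lem:kink} and $A\le3M$,
\begin{align*}
2(\OPT-\Rev)&\ge M|X_{\mathsf L}-\rho|+\E[Y(\sigma-\one_G)]\\
&=M|X_{\mathsf L}-\rho|+y(X_{\mathsf L}-\rho)+\E[(Y-y)(\sigma-\one_G)]\\
&\ge2^{-k-1}\,|\sigma(z^*)-\one_G(z^*)|.
\end{align*}
Welfare never exceeds $3M$, so $\OPT\le3M$. With $\epsilon=2^{-k-6}/M$ we obtain $|\sigma(z^*)-\one_G(z^*)|\le3/16$. Run the mechanism at $(\mathsf L,z^*)$, cutting it off at $16$ times the bound on its expected time. This decides whether $z^*\in G$ with error at most $1/4$, and repetition proves~(a).

For~(b), the sparsification lemma~\cite{IPZ01} and the textbook reduction show that the hypothesis implies a bound $2^{\Omega(k)}$ for Subset Sum with $k$ numbers of $O(k)$ bits. Two knapsack counts decide such an instance, and for these counts $1/\epsilon=2^{O(k)}$.
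\end{proof}

\subsection{The Number of Oracle Calls}
\begin{theorem}\label{thm:query}
Suppose a mechanism meets the incentive and payoff guarantees of Theorem~\ref{thm:framework} in every cancellable setting with an exact oracle. Then for all small $\epsilon$ it makes $\Omega\big(\epsilon^{-2}/\log^2(1/\epsilon)\big)$ oracle calls in the worst case, already on settings with $\ell=\poly(\log(1/\epsilon))$.
\end{theorem}
\begin{proof}
Let $k=\lceil2\log_2(1/\epsilon)\rceil+1$. The setting hides a function $h:\{0,1\}^k\to\{0,1\}$ that equals $1$ on all strings of even parity. The public part consists of a string $z\in\{0,1\}^k$ and a small or full service for buyer $0$. Full service is feasible only if $h(z)=1$. We take $\rho=3/4$ and $M=2$. Buyer $j\in[k]$ has a uniform bit $t_j$ as his type, and has value $\one[z_j=t_j]$. Private parts are payments in $\{0,\ldots,6\}$, admissible when at most the reported value. Write $t=(t_1,\ldots,t_k)$ and $p=\Pr_t[h(t)=1]$.

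\smallskip\noindent{\em Each call reveals one bit.} Once payments are optimized, the oracle's objective is a function of the service plus a sum of functions of the single bits $z_j$. Let $z^*$ maximize this sum. A second best string differs from $z^*$ in one bit. If $h(z^*)=0$, then $z^*$ is odd, so this second best string is even and permits full service. Hence there is an exact oracle that reads only $h(z^*)$.

\smallskip\noindent{\em A good mechanism reveals $(\rho-p)^+$.} Consider the rule that always gives full service to $\mathsf H$, and gives it to $\mathsf L$ with total probability $\rho$, using profiles with $h(t)=1$ first. It sets $z=t$, except that it flips the first bit when it gives full service and $h(t)=0$. Everyone pays his reported value. A lying buyer $j\ge1$ gains $1$ when his bit is flipped and loses $1$ otherwise. Flips happen only at odd profiles, which have probability $1/2$ given his report. So the rule is BIC, and
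\[
2\,\OPT\ge3(1+\rho)M+2k-(\rho-p)^+-(1-p).
\]
For any BIC, IR rule, let $q_{\mathsf L}$ and $q_{\mathsf H}$ be the probabilities of the event ``full service and $z\ne t$'' given the type of buyer $0$. Then $q_{\mathsf L}\ge(X_{\mathsf L}-p)^+$, $q_{\mathsf H}\ge X_{\mathsf H}-p$, and $2\,\Rev\le P_{\mathsf L}+P_{\mathsf H}+2k-q_{\mathsf L}-q_{\mathsf H}$. Lemma~\ref{lem:kink} gives
\[
2(\OPT-\Rev)\ge2|X_{\mathsf L}-\rho|+q_{\mathsf L}-(\rho-p)^+\ge\big|q_{\mathsf L}-(\rho-p)^+\big|,
\]
where the last step uses $(\rho-p)^+-q_{\mathsf L}\le|X_{\mathsf L}-\rho|$. Since $\OPT\le k+6$, our mechanism satisfies $|q_{\mathsf L}-(\rho-p)^+|\le2\epsilon(k+6)$ for every $h$.

\smallskip\noindent{\em Counting the calls.} Let the values of $h$ on odd strings be independent bits of mean $\pi\in[1/4,1/2]$, and let $F(\pi)=\E_h[q_{\mathsf L}]$. The variable $p$ has mean $(1+\pi)/2$ and standard deviation at most $\epsilon$. With $\gamma=2\epsilon(k+7)$ we get
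\begin{equation}\label{eq:F}
\big|F(\pi)-\tfrac12(\tfrac12-\pi)\big|\le\gamma.
\end{equation}
Suppose the mechanism makes at most $Q$ calls. The event defining $q_{\mathsf L}$ is determined by $t$, the mechanism's coins and at most $Q$ independent hidden bits. Hence $F(\pi)=\sum_{j=0}^Qc_j\pi^j(1-\pi)^{Q-j}$, with coefficients $c_j\ge0$ that do not depend on $\pi$.

Let $\Delta=12\gamma$, which is at most $1/8$ for small $\epsilon$, and let $\pi_i=\frac12-i\Delta$ for $i=0,1,2$. We have $\pi_1^2\le(1+8\Delta^2)\pi_0\pi_2$, and the same holds for the numbers $1-\pi_i$. The Cauchy--Schwarz inequality gives
\[
F(\pi_1)^2\le(1+8\Delta^2)^Q\,F(\pi_0)\,F(\pi_2).
\]
By~(\ref{eq:F}), $F(\pi_0)\le\gamma$, $F(\pi_1)\ge5\gamma$ and $F(\pi_2)\le13\gamma$. So $(1+8\Delta^2)^Q\ge25/13$, and $Q=\Omega(\gamma^{-2})$.
\end{proof}

\appendix
\section{Instantiations of the Framework}\label{sec:applications}
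Each setting below is cancellable, so we only need to supply an oracle for Theorem~\ref{thm:framework}. All resulting mechanisms are exactly BIC and run in time $\poly(\ell,1/\epsilon)$.

\paragraph{\bf General Allocation Constraints}
In the model of~\cite{CDW13,COVZ21}, buyers have values $v_i(o,s)\in[0,V]$ over an arbitrary outcome set. There are no budgets, IR is ex-interim, and payments may be negative. We take the values to be integers. We are given an $\alpha$-approximation for {\em virtual welfare}, that is, for maximizing $\sum_{i,s}w_{is}v_i(o,s)$.

Under BIC, the ex-interim payments of one buyer's types differ by at most $V$. If all are negative, we may raise them equally until the largest is $0$. So we may assume that each lies between $-V$ and the ex-interim value of that type. It can then be realized by a lottery over the payments $-V$ and $v_i(o,t_i)$. We therefore let the admissible private parts be $-V$, $0$ and $v_i(o,t_i)$.

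In the oracle problem, the coefficient of $p_i$ does not depend on $o$. If it is non-negative, the best payment is $v_i(o,t_i)$, which only changes a weight. If it is negative, the best payment is $-V$, which adds a non-negative constant. So the virtual welfare algorithm is an $\alpha$-approximate oracle, and we obtain revenue $(\alpha-\epsilon)\OPT$. Together with Theorem~\ref{thm:hard}, this answers the question of~\cite{COVZ21} for explicitly given priors: the additive error can be made relative, but it cannot be removed unless $\mathrm P^{\#\mathrm P}=\mathrm{BPP}$.

\paragraph{\bf Multi-item Auctions}
Consider additive buyers with hard budgets and indivisible items, and let $a_i$ be a bundle and a payment. After payments are optimized, the oracle must choose an assignment $(x_{ij})$ that maximizes
\[
\sum_i\Big(\beta_i\min\Big\{B_i(t_i),\sum_jv_{ij}(t_i)x_{ij}\Big\}+\sum_jw_{ij}x_{ij}\Big),\qquad\beta_i\ge0,\ w_{ij}\in\R.
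\]
Daskalakis, Devanur and Weinberg~\cite{DDW15} give a polynomial time $1/3$-approximation for this problem, and derive an $\epsilon$-BIC auction with an additive loss. With their algorithm we get an exactly BIC, ex-post IR auction with revenue $(1/3-\epsilon)\OPT$. Section~\ref{sec:private} handles private budgets, with the grand bundle in place of $\hat q$ items.

\paragraph{\bf Non-linear Utilities and Large Supply}
Suppose each buyer in a multi-unit auction has an explicit list of pairs $(q,p)$, including $\bot$ with utility $0$, and arbitrary utilities on the other pairs. Negative payments are allowed. The dynamic program of Section~\ref{sec:multi-unit} is still an exact oracle, so we obtain $(1-\epsilon)\OPT$. This covers quitting rights with public budgets. There the utility $(v_i(q,s)-p)^+$ is linear in $p$ between consecutive points of $\{0,B_i\}\cup\{v_i(q,s):s\in T_i\}$, so only these payments are needed.

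If $m$ is written in binary, the oracle problem on such lists is a multiple-choice knapsack problem. After options with negative profit are discarded, it has an FPTAS~\cite{Law79}, and we again obtain $(1-\epsilon)\OPT$. This includes step valuations with listed breakpoints, since a quantity can be rounded down to the nearest breakpoint of any of the buyer's types.

\paragraph{\bf Budget Feasible Mechanisms}
An auctioneer with integer budget $B$ has value $v_i$ for the item of agent $i$, whose integer cost is $c_i(t_i)\ge0$. Let $a_i=(x_i,p_i)$, with $x_i\in\{0,1\}$, $p_i\ge c_i(t_i)x_i$ and $\sum_ip_i\le B$, and let $r_i=v_ix_i$. For fixed $(x_i)$ the payments form a simplex with integer vertices, so integer payments suffice. The oracle maximizes $\sum_i(\gamma_ix_i+\beta_ip_i)$ for given reals $\gamma_i,\beta_i$. Leftover budget earns $\beta=\max_i\beta_i^+$ per unit. The objective thus becomes
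\[
\beta B+\sum_ix_i\big(\gamma_i+(\beta_i-\beta)c_i(t_i)\big)\qquad\mbox{subject to}\quad\sum_ic_i(t_i)x_i\le B.
\]
This is a knapsack problem plus a non-negative constant, so it has an FPTAS. We obtain $(1-\epsilon)\OPT$ with costs in binary and no violation of the budget.

\section{Correlated Distributions}\label{sec:correlated}
For correlated types, BIC is defined using each buyer's posterior given his true type. The $\epsilon$-BIC result of~\cite{BGM13} extends to priors with bounded ratios of conditional probabilities. Theorem~\ref{thm:main} does not.

\begin{theorem}
Consider multi-unit auctions with three items, public budgets and a succinctly described correlated prior. Suppose the prior can be sampled and evaluated in polynomial time, and any two profiles have probabilities within a factor $3$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial time BIC, ex-post IR mechanism always has revenue at least $0.95\,\OPT$.
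\end{theorem}
\begin{proof}
Let $\Phi$ be a formula on $k$ variables, and let $M=800\cdot2^k$. All budgets are $2$. Buyer $0$ has a uniform type $t_0\in\{0,1\}$. His values for $1,2,3$ items are $(2,6,M)$ if $t_0=0$, and $(0,2,M)$ if $t_0=1$. Buyer $1$ has the known valuation $\min\{q,2\}$. Another $k+1$ buyers have zero values, and their types are bits $(z,y)\in\{0,1\}^k\times\{0,1\}$. The string $z$ is uniform and independent of $t_0$. If $z$ satisfies $\Phi$, then $y=t_0$ with probability $3/4$, and otherwise $y$ is uniform.

Suppose $\Phi$ is unsatisfiable, so that the types are independent. If buyer $0$ gets $q=0,1,2,3$ items, the total revenue is at most $(2,4,3,2)$ for $t_0=0$, and at most $(2,2,3,2)$ for $t_0=1$. The difference of his two valuations is $d(q)=(0,2,4,0)$. So the revenue is at most $4.5-d(q)/4$ for $t_0=0$, and at most $2+d(q)/4$ for $t_0=1$. Adding his two BIC constraints gives $\E[d\mid t_0=0]\ge\E[d\mid t_0=1]$. Hence $\OPT\le3.25$.

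Suppose $\Phi$ is satisfiable. With probability $0.99$, sell $1+t_0$ items to buyer $0$ at price $2$, and sell the rest to buyer $1$ at his value. With probability $0.01$, give all three items to buyer $0$ for free if $z$ satisfies $\Phi$ and his report equals $y$, and otherwise allocate nothing. Lying gains him at most $4$ from the first branch, and costs him at least $0.01\cdot2^{-k}M/2=4$ from the second. So this rule is BIC, and $\OPT\ge0.99\cdot3.5$. Thus $0.95\,\OPT>3.29$.

The revenue of each run lies in $[0,4]$. A constant number of runs on sampled profiles therefore distinguishes the two cases.
\end{proof}

\section{A Constant Number of Items}\label{sec:constant}
Theorem~\ref{thm:hard} uses a growing number of items, and this is necessary.

\begin{theorem}
For every fixed $m$, an exactly optimal BIC, ex-post IR multi-unit auction with public budgets can be computed and run in polynomial time.
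\end{theorem}
\begin{proof}
If $n<m$, then $\LP(\mu)$ has polynomial size, so assume $n\ge m$. We run the algorithm of Lemma~\ref{lem:solve} on $\mu$ itself, representing each rule $\xi_\lambda$ by $\lambda$. The probabilities $\mu(\vt)$ are multiples of $D^{-n}$, so $\Lambda=\poly(\ell)$. With $\eta=2^{-3\Lambda-1}$, the value found is within $2^{-2\Lambda-1}$ of $\val(\mu)$. Both have denominators at most $2^\Lambda$, so they are equal. It remains to choose $\xi_\lambda$ so that $R(\xi_\lambda)$ and $G(\xi_\lambda)$ can be computed exactly.

Given $\lambda$, the contribution $\gamma_i(q,t_i)$ depends only on buyer $i$'s own report, and $\gamma_i(0,t_i)=0$. For each $q\ge1$, sort the pairs $(i,s)$ by decreasing $\gamma_i(q,s)$, with fixed tie-breaking. Let $S_q(\vt)$ list the first $m$ of the pairs $(i,t_i)$. If a buyer outside $S_q(\vt)$ gets $q$ items, then some buyer in $S_q(\vt)$ gets none, and can take over those items with no loss. So some optimal action gives $q$ items only to buyers in $S_q(\vt)$, for every $q$. We let $\xi_\lambda(\vt)$ be such an action, chosen as a function of the lists $S_1(\vt),\ldots,S_m(\vt)$.

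There are at most $N^{m^2}$ tuples of lists. Each consistent tuple occurs on a product event: the listed buyers have their listed types, and every other buyer has a type that comes after the last entry of each list. The probability of such an event, also given $t_i=s$, is a product of $n$ known numbers. Summing over the tuples gives $R(\xi_\lambda)$ and $G(\xi_\lambda)$.
\end{proof}

\end{document}
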